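# Picard modular forms of weight one and $K_2$ of CM abelian varieties

Claude

*Autonomous unpublished manuscript*

**Introduction.**

This paper proves Beilinson's formula at $s=2$, up to an algebraic factor, for self-dual CM abelian varieties over an arbitrary CM field, provided that the central $L$-value is nonzero.

Let $K$ be a CM field, $F$ its maximal totally real subfield, and $d=[F:\mathbb Q]\ge2$. Let $\psi$ be an algebraic Hecke character of $K$ whose infinity type is a CM type, with $\psi(\bar{\mathfrak a})=\overline{\psi(\mathfrak a)}$. Let $A/K$ be the associated CM abelian variety. A subscript $\psi$ denotes the summand of $h^1(A)\otimes\bar{\mathbb Q}$ belonging to $\psi$.

Above each real place $v$ of $F$ fix a complex embedding of $K$ and a basis $a_v$ of the line $H^1(A_v,\bar{\mathbb Q})_\psi$. Beilinson's regulator at $v$ has values in $H^1(A_v,\mathbb R(1))$. Extended linearly, it sends $\xi\in H^2_{\mathcal M}(A,\bar{\mathbb Q}(2))_\psi\subset K_2(A)\otimes\bar{\mathbb Q}$ to a multiple $\operatorname{reg}_v(\xi)\,a_v$. We write $x\sim y$ for $x\in\bar{\mathbb Q}^\times y$.

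**Theorem 1.** *Assume that $L(\psi,1)\ne0$. Then there are $\xi_1,\dots,\xi_d\in H^2_{\mathcal M}(A,\bar{\mathbb Q}(2))_\psi$ such that*

$$(0.1)\qquad \det\big(\operatorname{reg}_v(\xi_j)\big)\ \sim\ \pi^{-d}L(\psi,2)\ \sim\ \pi^{d}L^{(d)}(\psi,0).$$

**Corollary.** *Let $C$ be a CM elliptic curve over a totally real field, or a Fermat quotient $y^p=x^a(1-x)^b$ over $\mathbb Q$ with $p$ prime and $p\nmid ab(a+b)$. If $L(C,1)\ne0$, then the leading coefficient of $L(C,s)$ at $s=0$ is a nonzero algebraic multiple of the regulator determinant of elements of $K_2(C)\otimes\bar{\mathbb Q}$.*

For imaginary quadratic fields such results are due to Bloch [3] and Deninger [5], and for modular curves to Beilinson [2]. Their elements come from elliptic or modular units. For the Fermat curves the conjecture has been tested numerically, see Otsubo [22]. A recent case of rank two, for a different motive, is treated in [1].

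Theorem 1 falls short of the full conjecture in three ways. It uses coefficients in $\bar{\mathbb Q}$, it gives no upper bound for the rank of $K_2$, and it assumes $L(\psi,1)\neq0$.

Our starting point is the weight one form of Kudla, Rapoport and Yang [15]. Its $\bar\partial$-derivative is the theta series of a negative definite binary space, and its positive Fourier coefficients are degrees of special cycles. Duke and Li [6], Ehlen [7] and Viazovska [28] showed that the periods of such $(0,1)$-forms are logarithms of algebraic numbers.

We replace $SL(2)$ by a group $G$ which is $SU(2,1)$ at each real place. A hermitian line which is negative at $k$ real places then gives a class in $H^{2k}(X,\omega)$, where $X$ is the Picard modular variety of $G$ and $\omega$ is the bundle of forms of weight one. The new feature is that these classes have nonzero cup products. A hermitian plane which is indefinite only at $v$ gives classes $c_v(\varphi)\in H^2(X,\omega^2)$. Here $\varphi$ is a Schwartz function attached to the finite part $\mathbb V$ of the plane, and $\mathbb V$ is taken to be the same for all $v$. In section 2 we use the cup products to prove the following.

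**Theorem 2.** *Assume that $L(\psi,1)\ne0$. For a suitable $\mathbb V$ there are algebraic vectors $\varphi_j$ and linear forms $\ell_j$ on $H^2(X,\omega^2)$, defined over $\bar{\mathbb Q}$, such that*
$$\det\big(\ell_j(c_v(\varphi_j))\big)\sim\pi^{-3d/2}L(\psi,2).$$

Period relations of this kind are in the spirit of the conjectures of Prasanna and Venkatesh [23] and Horawa [12]. In section 5 we show that the entries of the matrix are regulators.

**Theorem 3.** *There are constants $n_v\sim\pi^{1/2}$, depending on $\mathbb V$, with the following property. For all algebraic $\varphi$ and $\ell$ there is a $\xi\in H^2_{\mathcal M}(A,\bar{\mathbb Q}(2))_\psi$ with*
$$\operatorname{reg}_v(\xi)=n_v\,\ell(c_v(\varphi))\qquad\text{for all }v.$$

Theorem 1 follows from Theorems 2 and 3 and the functional equation.

The class $\xi$ is made from two rational equivalences on unitary Shimura varieties. One is among special cycles of codimension two, and comes from Kudla's modularity conjecture, proved in the recent preprint [24] of Raum. The other is among special curves. It comes from a vanishing theorem, proved in section 4, which rests on incoherence and uses Mok's classification [21]. We reach these varieties by multiplying with definite theta series. This is Borcherds's embedding trick, used for units in [7], [28], carried two steps further along a Koszul complex.

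**Notation.** We take $\bar{\mathbb Q}\subset\mathbb C$. Chow groups and motives have coefficients in $\bar{\mathbb Q}$. The set of real places of $F$ is $\Sigma$, and $[H]=H(F)\backslash H(\mathbb A)$. Let $\eta$ be the quadratic character of $K/F$. Let $\mu$ be the unitary character attached to $\psi$ or to $\bar\psi$; the choice is made in section 3. In either case $\mu|_{\mathbb A^\times}=\eta$ and $L(s,\mu)=L(\psi,s+\frac12)$.

**§1. Theta forms.**

Let $W_0$ be a skew-hermitian line over $K$, let $W_0^-$ be its negative, and put

$$(1.1)\qquad W=W_0\oplus W_0\oplus W_0^-,\qquad W'=W\oplus W_0^-,\qquad W''=W'\oplus W_0,\qquad G=SU(W).$$

Note that $W'$ is split. For a hermitian space $V$ and any one $W_*$ of these spaces, we use the Weil representation of $U(V)\times U(W_*)$. The splitting over $U(V)$ is given by $\mu$ for $W_0$, by $\mu^{-1}$ for $W_0^-$, and by the product for a sum. Since $\mu_v(z)=(z/|z|)^{\pm1}$, we can choose the signs of $W_0$ so that the Gaussian of $V_v\otimes W_0$ is $U(V_v)$-invariant whenever $V_v$ is positive definite. We do so.

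Let $\mathbb V$ be a hermitian space of rank $m$ over the finite adèles of $K$. For $I\subset\Sigma$, let $V_I$ be the global space with finite part $\mathbb V$, with signature $(m-1,1)$ at the places in $I$ and $(m,0)$ at the others. It exists for exactly one parity of $|I|$, which we call the *parity* of $\mathbb V$. Parity is additive in direct sums. The odd spaces are the finite parts of the totally definite incoherent collections.

Consider a Schrödinger model attached to a rational Lagrangian, and the Gaussian $\varphi^0$ attached to orthogonal $K$-bases of $V$ and $W_*$. A vector is *algebraic* if it is a sum of terms $P(\sqrt\pi\,x)\varphi^0(x)\otimes\varphi_f$, where the polynomial $P$ has algebraic coefficients and $\varphi_f$ has algebraic values. By partial Fourier transform, this notion does not depend on the Lagrangian.

Let $S(\mathbb V,W_*)$ be the $\bar{\mathbb Q}$-space of algebraic vectors in the finite part. Once $V_{I,f}\simeq\mathbb V$ is fixed, its identification with the finite part for $V_I$ is unique up to $\bar{\mathbb Q}^\times$, and we fix one. For split $W_*$ of dimension $2g$ we use the canonical model $S(\mathbb V^g)$.

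**Lemma 1.1.** *(i) There are $p_v>0$ such that the following holds, with $r=\prod_vp_v^{1/2}$ and $r_v=\pi^{1/2}p_v$. Let $N$ be a totally positive or totally negative line, and $W_*=W_0$ or $W_0^-$. Consider an algebraic vector of Fock degree $1$ at the places in $I$ and $0$ at the others. Its theta value lies in $\bar{\mathbb Q}\,r\prod_{v\in I}r_v$.*

*(ii) Given a nonzero archimedean vector and a nonzero vector at one finite place, there is an algebraic vector at the remaining places for which the theta value is nonzero.*

*Proof.* (i) Up to complex conjugation, the value is $\pi^{|I|/2}$ times the value, at a CM point of fixed CM type, of a Hilbert modular form with algebraic Fourier coefficients. This form has weight $\frac32$ at the places in $I$ and $\frac12$ at the others. Take for $p_v$ the absolute values of Shimura's periods [26].

(ii) Choose a rational point at which both given functions are nonzero, and shrink the support at the remaining places around it. □

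Let $\Gamma\subset G(F)$ be a neat congruence subgroup, to be shrunk when necessary. Let $Y$ be the quotient by $\Gamma$ of the product of $d$ complex $2$-balls, and $X$ a smooth toroidal compactification with boundary $D$. Both are defined over $\bar{\mathbb Q}$. Theta series of totally positive spaces of rank $m$ are sections of $\omega^m$, and $K_X\simeq\omega^3(-D)$.

We give $\omega$ the $\bar{\mathbb Q}$-structure for which $r^{-m}f|_G$ is algebraic whenever $f$ is a hermitian modular form of weight $m$ on $U(W')$ with algebraic Fourier coefficients. By Lemma 1.1, the holomorphic theta series on $G$ attached to totally positive spaces and algebraic vectors are then algebraic.

We use the following results of Harris [10]. The groups $H^*(X,\omega^m)$ and $H^*(X,\omega^m(-D))$ are computed by forms of moderate growth and of rapid decay, and Serre duality is given by integration. The image $H^*_!$ of the second group in the first is spanned by square integrable harmonic forms, and the harmonic cusp forms inject into it.

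Now let $V_v$ have signature $(n,1)$. The Fock space of $V_v\otimes W_v$ is the polynomial ring in $x_{jk},y_j,u_k,w$, where $1\le j\le n$ and $k=1,2$. Let $\zeta_j$ be the standard $(1,0)$-covectors on the ball of $V_v$, and $\eta_1,\eta_2$ the standard $(0,1)$-covectors on the ball of $W_v$. Up to nonzero algebraic constants, the operators $\partial,\bar\partial$ on the first ball and $\bar\partial_Y=\sum\eta_kY_k$ on the second are given by

$$(1.2)\qquad \partial=\sum_j\zeta_j\Big(\sum_kx_{jk}u_k+\partial_{y_j}\partial_w\Big),\quad \bar\partial=\sum_j\bar\zeta_j\Big(y_jw+\sum_k\partial_{x_{jk}}\partial_{u_k}\Big),\quad Y_k=u_kw+\sum_j\partial_{x_{jk}}\partial_{y_j}.$$

Put $\alpha_k=\sum_jx_{jk}\zeta_j$ and $\beta=\sum_jy_j\bar\zeta_j$. These are the closed forms of Kudla and Millson [14] for the three lines of $W$. Define

$$(1.3)\qquad \phi_1=w\,\eta_1\eta_2,\qquad \phi_2=\alpha_1\eta_2-\alpha_2\eta_1,\qquad \phi_3=\alpha_1\alpha_2\beta .$$

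With our splitting, $U(n)\times U(1)\subset U(V_v)$ acts on the vacuum by the inverse of its character on $w$. Comparing weights, one finds that the $\phi_i$ are invariant forms with values in $\omega^{n+1}$. Their types on the ball of $V_v$ are $(0,0)$, $(1,0)$ and $(2,1)$. If $V_v=V'\oplus L$ with $L$ positive, then $\phi_i$ restricts to the form $\phi_i$ of $V'$ tensored with the vacuum of $L$. The next lemma is an analogue of the transgression formulas of [4], [8].

**Lemma 1.2.** *After rescaling the $\phi_i$ by nonzero algebraic constants independent of $n$,*
$$\bar\partial_Y\phi_1=0,\qquad\bar\partial_Y\phi_2=\partial\phi_1,\qquad\bar\partial_Y\phi_3=\partial\bar\partial\phi_2,\qquad d\phi_3=0 .$$

*Proof.* The first and last identities are clear. The second says that $Y_1\alpha_1+Y_2\alpha_2=w(u_1\alpha_1+u_2\alpha_2)=\partial w$. For the third, put $\Omega=\sum\zeta_j\bar\zeta_j$. Then $\bar\partial\alpha_k=w\beta\alpha_k$, so
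$$\partial\bar\partial\alpha_k=w(u_1\alpha_1+u_2\alpha_2)\beta\alpha_k+\Omega\alpha_k .$$
Hence $Y_1\phi_3=u_1w\phi_3-\Omega\alpha_2=-\partial\bar\partial\alpha_2$ and $Y_2\phi_3=u_2w\phi_3+\Omega\alpha_1=\partial\bar\partial\alpha_1$. □

Suppose that $m=1$, or that $m=2$ and $I\ne\emptyset$. For $\varphi\in S(\mathbb V,W)$, form the theta series of $V_I$ with $\phi_1$ at the places in $I$ and the vacuum at the others. For each point $z$ of the Shimura variety of $U(V_I)$, it is a closed $(0,2|I|)$-form on $Y$ of moderate growth, with values in $\omega^m$.

Its cohomology class is locally constant in $z$. Indeed, by Lemma 1.2 the class is an antiholomorphic function of $z$, and each component of the Shimura variety is either compact or a Hilbert modular variety of dimension $d\ge2$. Define

$$(1.4)\qquad c_I(\varphi)\in H^{2|I|}(X,\omega^m)$$

to be the average of this class over the set of components, which is $U(1)(F)\backslash U(1)(\mathbb A_f)$ by means of the determinant. The map $c_I$ is $U(\mathbb V)$-invariant. We write $c_v=c_{\{v\}}$.

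**Lemma 1.3.** *Let $\mathbb N,\mathbb N'$ be lines with the parities of $|I|,|J|$, where $I\cup J\ne\emptyset$. Let $\varphi\in S(\mathbb N,W)$ and $\varphi'\in S(\mathbb N',W)$. Then $c_I(\varphi)c_J(\varphi')=0$ if $I\cap J\ne\emptyset$. Otherwise*
$$c_I(\varphi)\,c_J(\varphi')=t(I,J)\,c_{I\cup J}(\varphi\otimes\varphi'),$$
*where $t(I,J)\in\bar{\mathbb Q}^\times$ does not depend on $\varphi,\varphi'$.*

*Proof.* The first statement holds for reasons of degree. In the second case $N_I\oplus N'_J\simeq V_{I\cup J}$ for $\mathbb V=\mathbb N\oplus\mathbb N'$. The product is the average of the theta series of this plane over the special points of the torus $U(N_I)\times U(N'_J)$, and the determinant maps the torus onto $U(1)$. The constant comes from our identifications of models. □

**§2. The period determinant.**

In this section we assume that $L(\frac12,\mu)\ne0$ and prove Theorem 2. For a hermitian line $N$, let $\Pi(N)$ be the space of functions on $[G]$ obtained by integrating the theta kernel of $N\otimes W$ over $[U(N)]$.

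**Proposition 2.1.** (Gelbart and Rogawski [9], [25]) *(i) The space $\Pi(N)$ is a nonzero irreducible subspace of the discrete spectrum. Its local components are the coinvariants of the local Weil representations, and they determine the localizations of $N$. Every irreducible subspace of the discrete spectrum which agrees with $\Pi(N)$ at almost all split places equals $\Pi(N')$ for some $N'$.*

*(ii) The space $\Pi(N)$ is cuspidal unless the theta kernel of $N\otimes W_0$ has nonzero integral over $[U(N)]$. Since $L(\frac12,\mu)\ne0$, this happens for exactly one line $N_0$. This line is totally positive.*

In the references these facts are stated for $U(W)$. They pass to $G$, because discrete representations of $G$ extend to $U(W)$ and the local components in question have no nontrivial self-twists.

For $\mathbb V$ of rank one or two, and $1\le k\le d$ of the same parity, put

$$(2.1)\qquad P_k(\mathbb V)=\Big\{(x_I)_{|I|=k}\ :\ \sum_Ix_Ic_I(\varphi)\text{ is algebraic for all }\varphi\in S(\mathbb V,W)\Big\}\subset\mathbb C^{\binom dk}.$$

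**Lemma 2.2.** *For a line $\mathbb N$, the space $P_k(\mathbb N)$ is a $\bar{\mathbb Q}$-structure on $\mathbb C^{\binom dk}$.*

*Proof.* The $U(1)$-invariants of the Fock space have bidegree $(j,j)$ in $(x,y)$ if $N_v$ is positive, and bidegree $(j,j+1)$ in $(u,w)$ if $N_v$ is negative. So their Dolbeault complex with values in $\omega$ is spanned by the vacuum in the first case and by $\phi_1$ in the second.

Let $\Pi_f$ be the common finite part of the $\Pi(N_I)$. By Proposition 2.1 and [10], the maps $c_I$ with $|I|=k$ form a basis of $\operatorname{Hom}_{G(\mathbb A_f)}(\Pi_f,\varinjlim_\Gamma H^{2k}_!(X,\omega))$. This space is defined over $\bar{\mathbb Q}$. □

**Lemma 2.3.** *For all $\mathbb V$ of rank two, with at most one exception, the maps $c_J$ with $|J|=k$ are linearly independent over $\mathbb C$.*

*Proof.* We first produce one nonzero triple product. Let $V=N\oplus N_0$ with $N$ totally positive. Let $\theta_V(\Phi)$ be the integral over $[U(V)]$ of the holomorphic theta series of $V\otimes W$.

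Write $W$ as the sum of a hyperbolic plane and $W_0$, and accordingly $\Phi=\Phi_1\otimes\Phi_0$. Concentrate $\Phi_1\in S(V_f)$ near a generator $x$ of $N$. Unfolding shows that the Fourier coefficient of index $(x,x)$ is a nonzero multiple of the integral over $[U(N_0)]$ of the theta series of $\Phi_0$. By Proposition 2.1(ii) this is nonzero for some $\Phi_0$. Thus $\theta_V\ne0$.

The forms $\theta_V(\Phi)$ are cuspidal, since at a split place the Weil representation of $V\otimes W_0$ has no $U(V)$-invariant functional. At such a place, $\Pi(N)$ and $\theta_V$ have the local components $\nu\times1_{GL_2}$ and $(\nu\circ\det)\times1_{GL_1}$, for the same character $\nu$. On $SL_3$ these are dual to each other. So the conjugates of the $\theta_V(\Phi)$ lie in a sum of spaces $\Pi(N'')$. They are antiholomorphic, so the $N''$ are totally negative and the archimedean vectors are $w$. Hence
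$$\int_Y\theta_V(\Phi)\,c_\Sigma(\varphi'')\not\equiv0$$
for one such $N''$.

Before integration over $[U(V)]$, this integral is an automorphic form on $U(V)$ whose constituents are characters at almost all split places. It therefore factors through the determinant, and we may average it over a maximal torus instead. Choose $V=N_1\oplus N_2$ with $N_1,N_2\not\simeq N_0$. We obtain

$$(2.2)\qquad \int_Yc_\emptyset(\varphi_1)\,c_\emptyset(\varphi_2)\,c_\Sigma(\varphi'')\not\equiv0 .$$

Put $\mathbb U=\mathbb N_1\oplus\mathbb N_2\oplus\mathbb N''$. Given $\mathbb V$ and $J\ne\emptyset$, write $\mathbb V\simeq\mathbb N_1\oplus\mathbb N'$ and $\mathbb U\simeq\mathbb V\oplus\mathbb N$, and put $I=\Sigma\setminus J$. The parities match. We exclude the one $\mathbb V$ for which $\mathbb N$ is the finite part of $N_0$. Then all the weight one classes that occur are cuspidal.

We have $\mathbb N_2\oplus\mathbb N''\simeq\mathbb N'\oplus\mathbb N$. By Lemma 1.3, the products $c_\emptyset(\varphi_2)c_\Sigma(\varphi'')$ and the products $c_J(\varphi')c_I(\varphi)$ have the same span. So (2.2) gives $\int c_\emptyset(\varphi_1)c_J(\varphi')c_I(\varphi)\not\equiv0$. Applying Lemma 1.3 to the first two factors, we see that the map $c_J$ of $\mathbb V$ pairs nontrivially with $c_I$. The maps $c_{J'}$ with $J'\neq J$ pair trivially with $c_I$. □

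**Lemma 2.4.** *Let $t(x^1,\dots,x^d)=\sum_{\sigma\in S_d}t_\sigma\prod_ix^i_{\sigma(i)}$, with $t_\sigma\in\bar{\mathbb Q}^\times$. Let $g\in GL_d(\mathbb C)$, and suppose that $t$ takes values in $\lambda\bar{\mathbb Q}$ on $(g\bar{\mathbb Q}^d)^d$. Then $\lambda\sim\det g$.*

*Proof.* Let $H\subset GL_d$ be the stabilizer of the line $\mathbb Ct$, and $\nu$ its character on that line. The diagonal torus is a maximal torus of $H^0$, and $\nu=\det$ on it. Hence $\nu=\det$ on $H^0$.

Write $t\circ g=\lambda t'$ with $t'$ algebraic. The coset $Hg=\{h:t\circ h\in\mathbb Ct'\}$ is defined over $\bar{\mathbb Q}$. So $g=uh$ with $u\in H^0$ and $h$ algebraic, and $\lambda\sim\nu(u)=\det u\sim\det g$. □

**Proposition 2.5.** *For a line $\mathbb N$ with the parity of $d$, we have $P_d(\mathbb N)=\bar{\mathbb Q}\cdot\pi^{3d/2}L(\frac32,\mu)^{-1}$.*

*Proof.* Regard sections as functions on $G(\mathbb A)$, and let $z_0$ be the base point given by (1.1). By Lemma 1.1, the theta series of a totally positive line have values in $\bar{\mathbb Q}r^3$ at $z_0$. So a section of $\omega^k$ is algebraic exactly when all its $G(\mathbb A_f)$-translates have values in $\bar{\mathbb Q}r^{3k}$ there.

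The derivatives of these series along the coordinates $z_{v1},z_{v2}$ correspond to the vectors $x_{1k}y_1$, and have values in $\bar{\mathbb Q}r^3r_v^2$. By Lemma 1.1(ii), the value and the $2d$ derivatives are linearly independent functionals of $\varphi$. Differentiating quotients of theta series, we find that the $r_v^2\,dz_{vk}$ form an algebraic basis of the cotangent space at $z_0$. Since $\prod r_v=\pi^{d/2}r^2$, the algebraic isomorphism $\omega^3\simeq K_Y$ is

$$(2.3)\qquad f\longmapsto \pi^{2d}r^{-1}f\,dz .$$

Let $f$ be the coefficient function of a nonzero form $c_\Sigma(\varphi)$. Then $\bar f$ is a holomorphic cusp form of weight two. Its translates have values in $\bar{\mathbb Q}r^3\prod r_v$ at $z_0$, so $\pi^{-d/2}r\bar f$ is algebraic. By (2.3), the Serre pairing of this section with $c_\Sigma(\varphi)$ is

$$(2.4)\qquad \sim\ \pi^{-2d}\cdot\pi^{2d}r^{-1}\cdot\pi^{-d/2}r\int_Y|f|^2=\pi^{-d/2}\int_Y|f|^2 .$$

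Here the invariant measure is Lebesgue measure at $z_0$, so that $\operatorname{vol}(Y)\sim\pi^{2d}$.

Rallis's inner product formula holds here in the convergent range [17]. It expresses $\operatorname{vol}(Y)^{-1}\int_Y|f|^2$, up to a rational factor, as the integral of the matrix coefficient of our vector over $U(1)(\mathbb A)$, for the measure giving $[U(1)]$ volume one. The unramified local factors are those of $L(\frac32,\mu)/L(3,\eta)$, and the remaining factors are algebraic. Since $L(3,\eta)\sim\pi^{3d}$, the number (2.4) is $\sim\pi^{-3d/2}L(\frac32,\mu)$. □

*Proof of Theorem 2.* Call two $\bar{\mathbb Q}$-structures equivalent if they differ by a diagonal algebraic matrix. Let $\mathbb V=\mathbb N\oplus\mathbb N'$ be non-exceptional, with $\mathbb N'$ even. The forms $c_\emptyset(\varphi')$ are algebraic, so Lemma 1.3 gives $\operatorname{diag}(t(I,\emptyset))P_k(\mathbb N)\subset P_k(\mathbb V)$. By Lemma 2.3, $P_k(\mathbb V)$ has dimension at most $\binom dk$ over $\bar{\mathbb Q}$, so equality holds.

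Any two lines of the same parity embed in a common non-exceptional plane with even complements. Thus, for fixed $k$, all the $P_k(\mathbb N)$ and all the non-exceptional $P_k(\mathbb V)$ are equivalent. Denote one of them by $P_k$.

Lemma 1.3 now gives bilinear maps $P_k\times P_1\to P_{k+1}$ of the form
$$(x,x')\mapsto\Big(\sum_{v\in J}t_{J,v}\,x_{J\setminus v}\,x'_v\Big)_J,\qquad t_{J,v}\in\bar{\mathbb Q}^\times .$$
Their composite $P_1^d\to P_d$ has the form considered in Lemma 2.4. Choose $\mathbb V$ odd and non-exceptional, and write $P_1(\mathbb V)=g\bar{\mathbb Q}^d$. By Lemma 2.4 and Proposition 2.5, $\det g^{-1}\sim\pi^{-3d/2}L(\frac32,\mu)$.

The maps $\epsilon_i=\sum_vg_{vi}c_v$ are algebraic and linearly independent. Choose algebraic $\varphi_j,\ell_j$ with $\det(\ell_j\epsilon_i(\varphi_j))\ne0$. Then $\det(\ell_jc_v(\varphi_j))\sim\det g^{-1}$. □

**§3. Special cycles and Albanese maps.**

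Let $\mathbb V$ be odd, of rank $m\ge2$. There is a tower of smooth projective varieties $\operatorname{Sh}(\mathbb V)_U$ of dimension $m-1$ over $K$, indexed by the neat compact open subgroups $U\subset U(\mathbb V)$. At a complex embedding above $v$ it becomes the Shimura variety of $V_{\{v\}}$. We choose the embedding which gives the complex structure of section 1; this choice affects $\operatorname{reg}_v$ only by a factor in $\bar{\mathbb Q}^\times$.

For $L$ totally positive there are maps $\operatorname{Sh}(\mathbb V)\to\operatorname{Sh}(\mathbb V\oplus L)$, which are the natural ones at every $v$. See [18, §3] and [19, Appendix C]. For $\varphi\in S(\mathbb V^g)$, let $Z_g(\varphi)$ be Kudla's generating series of special cycles, with coefficients in $CH^g(\operatorname{Sh}(\mathbb V))$.

**Theorem 3.1.** *(i)* (Liu [18], Raum [24]) *The series $Z_g(\varphi)$ is a holomorphic automorphic form of weight $m$ on $U(g,g)$, with values in a finite dimensional subspace of the Chow group. The map $Z_g$ is equivariant for $U(\mathbb V)\times U(g,g)(\mathbb A_f)$.*

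*(ii)* ([18]) *The restriction of $Z_g(\varphi\otimes\varphi_L)$ to $\operatorname{Sh}(\mathbb V)$ is $Z_g(\varphi)$ times the theta series of $\varphi_L$.*

*(iii)* (Kudla and Millson [14]) *At each $v$, the class $(2\pi i)^g[Z_g(\varphi)]$ is represented by the theta series of $\alpha_1\cdots\alpha_g\beta_1\cdots\beta_g\otimes\varphi$, times a nonzero algebraic constant depending only on $g$.*

Let $\alpha_v(\varphi)$, for $\varphi\in S(\mathbb V,W_0)$, be $r^{-m}$ times the theta series of $\alpha_1\otimes\varphi$. Let $\beta_v(\varphi)$, for $\varphi\in S(\mathbb V,W_0^-)$, be $r^{-m}$ times the theta series of $\beta\otimes\varphi$. The first are holomorphic $1$-forms on $\operatorname{Sh}(\mathbb V)_v$, and the second are their conjugates. Such forms go back to Shimura [26].

For $m\ge3$, Liu [19, Proposition 4.13, Theorem 4.18] proves the following. The representation $H^1(\operatorname{Sh}(\mathbb V)_v,\mathbb C)$ is a sum of pairwise non-isomorphic irreducible representations, all of them theta lifts from lines. The part belonging to a splitting character is spanned by the pullbacks of one eigenline in $H^1$ of the corresponding CM abelian variety, under $K$-homomorphisms from the Albanese variety. We choose between $\mu$ and $\bar\mu$ so that the part containing the $\alpha_v(\varphi)$ comes from the line in $H^1(A^\vee)$ dual to $H^1(A)_\psi$.

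**Lemma 3.2.** *The classes of $\alpha_v(\varphi)$ and $\beta_v(\varphi)$ lie in $\pi^{1/2}H^1(\operatorname{Sh}(\mathbb V)_v,\bar{\mathbb Q})$.*

*Proof.* By restriction and Lemma 1.1, we may assume that $m\ge3$. Fix a central character. By multiplicity one, the corresponding part of $\alpha_v$ is $t$ times an algebraic map, for some $t\in\mathbb C^\times$.

Apply Theorem 3.1(iii) to the split plane $W_0\oplus W_0^-$. It shows that $[\alpha_v\wedge\bar\alpha_v]$ is $r^{-2m}$ times a CM value of a Hilbert modular form of weight $m$ with coefficients in $2\pi i\,H^2(\bar{\mathbb Q})$. Hence $t\bar t\sim\pi$.

Conjugation of coordinates in an orthogonal basis of $V_{\{v\}}$ gives a diffeomorphism of the tower. It also gives a symplectic isomorphism $V\otimes W_0\simeq V\otimes W_0^-$, compatible with the splittings. So the diffeomorphism carries the forms $\alpha_v(\varphi)$ to the conjugates of such forms, with algebraic vectors and the same central character. Hence $t\sim\bar t$. □

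**Proposition 3.3.** *There are equivariant maps $\Delta:S(\mathbb V,W_0)\to CH^1(\operatorname{Sh}(\mathbb V)\times A)$, for all odd $\mathbb V$ of rank at least two, with the following properties.*

*(i) At each $v$ the class of $\Delta(\varphi)$ is $b_v(\varphi)\wedge a_v$, where $b_v(\varphi)$ is a holomorphic $1$-form with algebraic periods.*

*(ii) The restriction of $\Delta(\varphi\otimes\varphi_L)$ to $\operatorname{Sh}(\mathbb V)\times A$ is $r^{-\dim L}\theta(\varphi_L)\Delta(\varphi)$, where $\theta$ denotes the theta value.*

*(iii) If $\mathbb V$ has rank two, there are $\varphi^+$ and $\varphi^-$ with $\int\beta_v(\varphi^-)\wedge b_v(\varphi^+)\sim\pi^{1/2}$ for all $v$.*

*Proof.* Fix a place $v_0$. We look for morphisms $\operatorname{Sh}(\mathbb V)\to A^\vee$, with coefficients in $\bar{\mathbb Q}$, which depend equivariantly on $\varphi$ and pull the Poincaré class back to $\pi^{-1/2}\alpha_{v_0}(\varphi)\wedge a_{v_0}$. We then let $\Delta(\varphi)$ be the pullback of the Poincaré bundle.

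The locally constant morphisms form a sum of characters of finite order. At a split place the Weil representation is a twist of $S(F_{\mathfrak p}^m)$, and the cuspidal supports of its constituents differ from those of all unitary characters. So an equivariant family of homomorphisms from the Albanese variety lifts uniquely to an equivariant family of morphisms.

This gives uniqueness. Together with Liu's theorem and Lemma 3.2, it gives existence for $m\ge3$. For $m=2$ we restrict from a space of rank three. Statement (ii) follows from uniqueness.

At any $v$, multiplicity one shows that $b_v(\varphi)$ is a linear combination of forms $\alpha_v$. This holds for $m\ge3$, and hence by restriction for $m=2$. This proves (i).

For (iii), choose $\varphi^+$ with $\alpha_{v_0}(\varphi^+)\ne0$. The homomorphism it defines is nonzero, so $b_v(\varphi^+)\ne0$ for every $v$. Each $b_v(\varphi^+)$ therefore pairs nontrivially with some $\beta_v$, and a general $\varphi^-$ works for all $v$. Now use Lemma 3.2. □

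**§4. A vanishing theorem for special curves.**

Fix a prime $\mathfrak p$ of $F$ which splits in $K$. Let $\mathfrak z_n$ be the Bernstein center of $GL_n(F_{\mathfrak p})$. Write $[a]$ for the string of characters $|\cdot|^{(a-1)/2},\dots,|\cdot|^{(1-a)/2}$.

For $n\ge k$, the space $S(M_{n\times k})$ embeds in the space of functions on matrices of rank $k$, which is an induced representation. Hence $\mathfrak z_n$ acts on it through the surjection $\mathfrak z_n\to\mathfrak z_k$ dual to the map of cuspidal supports

$$(4.1)\qquad \lambda\longmapsto\lambda^\vee\boxplus[n-k].$$

This holds up to the unitary twists given by the splitting characters. We twist parameters on $U(g,g)$ so that its splitting character does not appear.

Let $\mathbb V$ be odd of rank $m\ge7$. Let $R\subset CH_1(\operatorname{Sh}(\mathbb V))$ be the span of the coefficients of all the series $Z_{m-2}(\varphi)$.

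**Theorem 4.1.** *The space $R\otimes\mathbb C$ is a direct sum of generalized eigenspaces for $\mathfrak z_m$. No eigenvalue has the form $\tau\boxplus\chi[m-5]$, with $\tau$ a supercuspidal representation of $GL_5$ and $\chi$ a unitary character.*

*Proof.* Put $g=m-2$. The center $\mathfrak z_{2g}$ acts locally finitely on modular forms of weight $m$. So the first statement follows from Theorem 3.1(i) and (4.1).

Suppose that an eigenvalue of the stated form occurs, and let $l$ be a nonzero linear form supported on its eigenspace. The forms $l(Z_g(\varphi))$ are not all zero. At $\mathfrak p$ they have a cuspidal support of the shape

$$(4.2)\qquad \tau\boxplus\chi[m-5]\boxplus[m-4].$$

Let $h\le g$ be the least genus in which their images under the Siegel operator are not all zero. These images are holomorphic cusp forms on $U(h,h)$, and they form a quotient of $S(\mathbb V^h)$. Let $\Pi$ be an irreducible constituent of the representation they generate.

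The passage from genus $j$ to genus $j-1$ removes from (4.2) two characters, with exponents $\pm(m+1-2j)/2$. These must come from $[m-4]$, since the exponents of $\chi[m-5]$ lie in the other class modulo $\mathbb Z$. No exponent occurs twice in $[m-4]$. Hence

$$(4.3)\qquad 2h\ge m .$$

We claim that $\Pi$ can be chosen so that the Eisenstein series on $U(h+1,h+1)$ induced from $|\cdot|^s\otimes\Pi$ has a pole at $s_0=(2h+1-m)/2>0$.

Suppose first that $h<g$. The images in genus $h+1$ have a single nonzero proper constant term, and its exponent is $-s_0$. They are therefore square integrable and not cuspidal. Their non-cuspidal parts are residues of such Eisenstein series at $s_0$ [20].

Suppose next that $h=g$, and let $\boxplus_i\,\sigma_i[a_i]$ be the Arthur parameter of $\Pi$ [21]. By (4.1), almost all its Satake parameters at split places contain $[m-4]$. The exponents of the cuspidal representations $\sigma_i$ are less than $\frac12$ in absolute value. So the character $|\cdot|^{(m-5)/2}$ always comes from a summand with $a_i\ge m-4$.

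Now (4.2) consists of $\tau$ and of $2m-9$ characters, whose exponents are at most $(m-5)/2$. It follows that there is only one such summand, that its $\sigma_i$ is a character, and that $a_i=m-4$. This character is trivial at almost all split places, so it is trivial. The other summands contribute Euler products which converge absolutely for $\operatorname{Re}s>(m-4)/2$. Thus the rightmost pole of the partial $L$-function of $\Pi$ is at $(m-3)/2=s_0$. By [13, §2], the Eisenstein series has a pole there. This proves the claim.

Jiang and Wu [13, §3] show that, if $s_1$ is the largest pole of this Eisenstein series, then $\Pi$ has a nonzero theta lift to a hermitian space of dimension at most $2h+1-2s_1$, of the parity given by the splitting character. Going up the Witt tower, we find a global space $V'$ of dimension $m$ to which $\Pi$ lifts.

Each local component of $\Pi$ thus occurs in the Weil representation of the localization of $V'$. It also occurs for the localization of $\mathbb V$ at a finite place, and for the positive definite space at a real place. By the conservation relations [27], a representation of $U(h,h)$ can occur for two spaces in different Witt towers only if their dimensions add up to at least $4h+2$. In view of (4.3), $V'$ is totally positive with finite part $\mathbb V$. This is impossible, since $\mathbb V$ is odd. □

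**§5. The elements of $K_2$.**

We now prove Theorem 3. Fix $\mathbb V$ odd of rank two, and $\varphi^\pm$ as in Proposition 3.3(iii). Let $\varphi$ and $\ell$ be given. We replace $\varphi$ by the average of its translates under a set of representatives for the components. The theta series which defines $c_v(\varphi)$ then has the class $c_v(\varphi)$ at every point $z$, for every $v$. Put
$$\Phi_\emptyset=\varphi\otimes\varphi^-\otimes\varphi^+\in S(\mathbb V,W'').$$

*Auxiliary theta series.* Choose a split prime $\mathfrak p\nmid6$, with uniformizer $\varpi$, ring of integers $\mathcal O$ and additive character $e$ of conductor $\mathcal O$. Choose $n\ge1$ so large that $1+\varpi^nM_5(\mathcal O)\subset U(W'')(F_{\mathfrak p})$ fixes $\Phi_\emptyset$ and lies in the kernel of the splitting characters.

Choose $M\in M_5(\mathcal O)$ such that $M$ and its upper left $3\times3$ block have irreducible characteristic polynomials modulo $\mathfrak p$. A suitable Hessenberg matrix will do. Let $L$ be totally positive of dimension $5$. At $\mathfrak p$ the Weil representation of $L\otimes W''$ is $S(M_5(F_{\mathfrak p}))$, and we take the vector

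$$(5.1)\qquad x\longmapsto \mathbf 1_{1+\varpi M_5(\mathcal O)}(x)\;e\big(\varpi^{-n-1}\operatorname{tr}Mx\big).$$

It is a product of functions of the columns of $x$.

By Lemma 1.1, we can complete (5.1) to vectors $\Phi_i=\varphi_i\otimes\varphi_i^-\otimes\varphi_i^+\in S(L_f,W'')$, for $0\le i\le 2d$, with two properties. First, $\theta(\varphi_i^\pm)=r^5$. Second, the theta series $h_i$ of the $\varphi_i$, which have weight $5$, have no common zero on $Y$. For the second, choose each $h_i$ to be nonzero on every component of the zero locus of its predecessors.

For $J\subset\{0,\dots,2d\}$ put $\mathbb V_J=\mathbb V\oplus L^J$, $m_J=2+5|J|$ and $G_J=U(\mathbb V_J)$. Choose $\Gamma$ to fix $\varphi$ and all the $\varphi_i$. For $1\le|J|\le3$, let $S_J\subset S(\mathbb V_J,W'')$ be the $G_J$-module of vectors which are fixed by $\Gamma$ and on which $1+\varpi^nu$ acts by $e(|J|\varpi^{-1}\operatorname{tr}Mu)$. Then $\Phi_\emptyset\otimes\Phi_i\in S_{\{i\}}$, and tensoring with $\Phi_i$ maps $S_J$ to $S_{J\cup i}$.

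Modulo $\mathfrak p$, the matrix $|J|M$ lies in no proper parabolic subalgebra. So the vectors in $S_J$ vanish in every proper Jacquet module of $GL_5(F_{\mathfrak p})$. The same holds for $G(F_{\mathfrak p})=SL_3(F_{\mathfrak p})$. This has two consequences.

First, all theta series and generating series attached to $S_J$ are cuspidal on $G$, and so are the $h_i$.

Second, by (4.1), $\mathfrak z_{m_J}$ acts on $S_J$ through a closed set of cuspidal supports of the form $\tau\boxplus\chi[m_J-5]$. Let $R_J$ be the space of special curves on $\operatorname{Sh}(\mathbb V_J)$. By Theorem 4.1, the center separates the contragredient of $S_J$ from each generalized eigenspace of $R_J$. So, in the category of smooth representations,

$$(5.2)\qquad H_a(G_J,S_J\otimes R_J)=0\qquad\text{for all }a\ge0 .$$

*The Koszul complex.* Let $\mathcal K$ be the complex of sheaves on $X$ with terms $\mathcal K^k=\bigoplus_{|J|=k+1}\omega^{m_J}(-D)$, for $k\ge0$, and with the Koszul differential of the $h_i$. Its terms have no higher cohomology, by the Kawamata–Viehweg theorem. The map $(h_i):\omega^2\to\mathcal K^0$ therefore induces a map

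$$(5.3)\qquad \delta:H^2(X,\omega^2)\longrightarrow H^2\big(H^0(X,\mathcal K^\bullet)\big),$$

defined over $\bar{\mathbb Q}$. On $Y$ the complex $\mathcal K$ is a resolution of $\omega^2$. Moreover $H^2(X,\omega^2)\to H^2(Y,\omega^2)$ is injective, by the higher Koecher principle [16], since the cusps have codimension $2d\ge4$. Hence $\delta$ is injective.

Choose an algebraic linear form $\ell'$ on $H^0(X,\mathcal K^2)$ which vanishes on coboundaries and satisfies $\ell'\circ\delta=\ell$.

The complex $H^0(X,\mathcal K^\bullet)$ is quasi-isomorphic to the total complex of rapidly decreasing Dolbeault forms with values in $\mathcal K$. The latter is a Fréchet complex with finite dimensional cohomology, so its coboundaries are closed. By the Hahn–Banach theorem, $\ell'$ extends to a continuous linear form on its term of degree two which vanishes on coboundaries. This is a family of linear forms $\ell_J$ on $(0,3-|J|)$-forms, for $1\le|J|\le3$, such that

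$$(5.4)\qquad \ell_J\circ\bar\partial_Y=\sum_{i\notin J}\pm\,\ell_{J\cup i}\circ h_i\quad(|J|=1,2),\qquad\qquad\sum_i\ell_{\{i\}}(h_ic)=\ell([c]).$$

The second identity holds for every closed $(0,2)$-form $c$ of moderate growth with values in $\omega^2$.

Write $S(\mathbb V_J,W'')=S(\mathbb V_J^2)\otimes S(\mathbb V_J,W_0)$. For $|J|=3$, define an equivariant map $Z_J:S_J\to CH^3(\operatorname{Sh}(\mathbb V_J)\times A)$ by linear extension of

$$(5.5)\qquad Z_J(\Psi\otimes\Psi')=\ell_J\big(r^{-m_J}Z_2(\Psi)|_G\big)\cdot\Delta(\Psi').$$

Since $\ell'$ vanishes on coboundaries, Theorem 3.1(ii) and Proposition 3.3(ii) give

$$(5.6)\qquad \sum_{i\notin J}\pm\,Z_{J\cup i}(\Phi\otimes\Phi_i)\big|_{\operatorname{Sh}(\mathbb V_J)\times A}=0\qquad(|J|=2,\ \Phi\in S_J).$$

*A complex of Shimura varieties.* For $1\le|J|\le3$, choose a resolution $F_{J,\bullet}\to S_J$ by sums of the projective modules $\bar{\mathbb Q}[G_J/U]$, with $U$ neat. Let $F_{\emptyset,0}=\bar{\mathbb Q}[G_\emptyset/U_\emptyset]$, where $U_\emptyset$ fixes $\Phi_\emptyset$, and map its generator to $\Phi_\emptyset$. Put
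$$P_k=\bigoplus_{a+3-|J|=k}F_{J,a}.$$

As in Wall's construction [29], there is a differential $\mathbf d=\sum_{j\ge0}\mathbf d_j$ on $P_\bullet$ of the following kind. The part $\mathbf d_j$ consists of $G_J$-maps $F_{J,a}\to F_{J',a+j-1}$, with $J\subset J'$ and $|J'\setminus J|=j$. The part $\mathbf d_0$ is given by the resolutions, and $\mathbf d_1$ lifts the Koszul maps $\pm\otimes\Phi_i$. Indeed, for $j\ge2$ the map $\sum_{0<i<j}\mathbf d_i\mathbf d_{j-i}$ goes from a complex of projective $G_J$-modules to a resolution, and it is zero on homology. So it is null-homotopic, and this defines $\mathbf d_j$ inductively.

Now replace each $\bar{\mathbb Q}[G_J/U]$ by $\operatorname{Sh}(\mathbb V_J)_U$. A $G_J$-map $\bar{\mathbb Q}[G_J/U]\to\bar{\mathbb Q}[G_{J'}/U']$ is a $U$-invariant combination of cosets $gU'$. The corresponding combination of translated natural maps is defined at a deeper level, and descends to a finite correspondence from $\operatorname{Sh}(\mathbb V_J)_U$ to $\operatorname{Sh}(\mathbb V_{J'})_{U'}$. This is compatible with composition.

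Thus $P_\bullet$ becomes a complex of sums of smooth projective $K$-varieties. Only finitely many summands will be used. An equivariant map from $S_J$ to cycles or to forms gives a cycle or a form on $F_{J,0}$.

The maps $Z_J$ give a class $Z\in CH^3(P_0\times A)$. It pulls back to zero on the $F_{J,1}$ with $|J|=3$, because $F_{J,1}\to S_J$ is zero. It pulls back to zero on the $F_{J,0}$ with $|J|=2$, by (5.6). So

$$(5.7)\qquad \mathbf d^*Z=0\quad\text{in }CH^3(P_1\times A).$$

The summand $F_{\emptyset,0}$ of $P_3$ is the Shimura curve $C=\operatorname{Sh}(\mathbb V)_{U_\emptyset}$. Let $P'_\bullet$ be the subcomplex with $J\ne\emptyset$. Our correspondences preserve special curves. The special curves on $F_{J,\bullet}$ form the complex $(F_{J,\bullet}\otimes R_J)_{G_J}$, which is exact by (5.2). Filtering by $|J|$, we see that the complex of special curves on $P'_\bullet$ is exact.

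Hence the cycle $\mathbf d[C]$ equals $\mathbf dy$ for some $y\in CH_1(P'_3)$. With $\mathfrak c=[C]-y$ we have

$$(5.8)\qquad \mathbf d\,\mathfrak c=0\quad\text{in }CH_1(P_2).$$

*The class $\xi$.* In Voevodsky's category over $K$, let $P_{01}$ and $P_{23}$ be the cones of $M(P_1)\to M(P_0)$ and $M(P_3)\to M(P_2)$. The middle differential gives a morphism $P_{23}[1]\to P_{01}$. By (5.7) and (5.8), the classes $Z$ and $\mathfrak c$ lift to morphisms
$$\tilde Z:P_{01}\otimes M(A)\to\bar{\mathbb Q}(3)[6],\qquad\tilde{\mathfrak c}:\bar{\mathbb Q}(1)[3]\to P_{23}.$$
The composite

$$(5.9)\qquad M(A)(1)[4]\longrightarrow P_{23}[1]\otimes M(A)\longrightarrow P_{01}\otimes M(A)\longrightarrow\bar{\mathbb Q}(3)[6]$$

is an element of $H^2_{\mathcal M}(A,\bar{\mathbb Q}(2))$. Let $\xi$ be its $\psi$-component. Note that no real place has been singled out in (5.9).

*The regulator.* Fix $v$. Complexified real Deligne cohomology is computed by Burgos's complex $\mathcal D^\bullet$ of smooth forms, and it is represented in the category of motives, compatibly with the regulator [11]. Our correspondences act on forms, so the cohomology of the cones is computed by the total complexes. In weight $3$, the relevant part of $\mathcal D^\bullet$ is
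$$\mathcal D^4=\mathcal A^{1,2}\oplus\mathcal A^{2,1}\longrightarrow\mathcal D^5=\mathcal A^{2,2}\longrightarrow\mathcal D^6=\mathcal A^{3,3}.$$
The differential $d_{\mathcal D}$ is $-\partial$ on $\mathcal A^{1,2}$ and $-2\partial\bar\partial$ on $\mathcal A^{2,2}$.

For $\Psi\in S(\mathbb V_J^2)$ and $k=1,2,3$, let $\Theta_k(\Psi)$ be $r^{-m_J}$ times the restriction to $G$ of the theta series for $W'$ with the following archimedean vector. At $v$ it is the product of $\phi_k$ with the form $\beta$ of the last line $W_0^-$. At the other places it is the vacuum. For $1\le|J|\le3$, define an equivariant map on $S_J$ by

$$(5.10)\qquad \Xi_J(\Psi\otimes\Psi')=\ell_J\big(\Theta_{|J|}(\Psi)\big)\wedge 2\pi i\,b_v(\Psi')\wedge a_v\ \in\ \mathcal D^{3+|J|}\big(\operatorname{Sh}(\mathbb V_J)_v\times A_v\big),$$

where $a_v$ is represented by an invariant form. For $k=0,1,2$, let $\Xi_k\in\mathcal D^{6-k}(P_k\times A)$ be given by $\Xi_J$ on the summands $F_{J,0}$, and by zero on the other summands.

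Lemma 1.2, the first identity of (5.4), and the restriction formulas give

$$(5.11)\qquad d_{\mathcal D}\Xi_0=0,\qquad d_{\mathcal D}\Xi_1=\mathbf d^*\Xi_0,\qquad d_{\mathcal D}\Xi_2=\mathbf d^*\Xi_1,$$

after rescaling by fixed signs and powers of $2$. Here the parts $\mathbf d_j$ with $j\ge2$ play no role, since they land in summands $F_{J,a}$ with $a\ge1$. By Theorem 3.1(iii), $\Xi_0$ represents the Deligne class of $Z$, up to a fixed nonzero algebraic constant which we suppress.

It follows that the cocycle $(\Xi_0,\Xi_1)$ differs from the Deligne class of $\tilde Z$ by the image of a class in $H^5_{\mathcal D}(P_1\times A,3)$. This difference does not affect (5.9). Indeed, its contribution is its pullback along a morphism $\bar{\mathbb Q}(1)[3]\to M(P_1)$. Since $P_1$ is smooth and projective, this morphism is zero in Betti cohomology, for reasons of weight. For the same reason, every class in $H^5_{\mathcal D}(P_1\times A,3)$ comes from $H^4(P_1\times A,\mathbb C)$.

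The pullback of $(\Xi_0,\Xi_1)$ to $P_{23}$ is $(\mathbf d^*\Xi_1,0)$. By (5.11) it is cohomologous to $(0,\pm\mathbf d^*\Xi_2)$, which comes from $P_3$. Hence the regulator of (5.9) at $v$ is

$$(5.12)\qquad \pm\frac1{2\pi i}\int_{\mathfrak c}\mathbf d^*\Xi_2 .$$

The form $\mathbf d^*\Xi_2$ vanishes on $P'_3$. On $C\times A$ it is $\sum_i\Xi_{\{i\}}(\Phi_\emptyset\otimes\Phi_i)$, which we evaluate by the second identity of (5.4). So (5.12) equals

$$(5.13)\qquad \kappa_v\;\ell\big(c_v(\varphi)\big)\,\Big(\int_{C_v}\beta_v(\varphi^-)\wedge b_v(\varphi^+)\Big)\,a_v ,$$

where $\kappa_v\in\bar{\mathbb Q}^\times$ depends only on our normalizations.

Finally, divide $\xi$ by the degree of $C$ over a curve of fixed level. The factor multiplying $\ell(c_v(\varphi))\,a_v$ is then independent of $\varphi$ and $\ell$, and it is $\sim\pi^{1/2}$ by Proposition 3.3(iii). This proves Theorem 3, and with it Theorem 1. □

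**§6. Examples and remarks.**

*Proof of the Corollary.* For an elliptic curve over a totally real field, let $K$ be the compositum of that field with the field of complex multiplication. For a Fermat quotient, let $K=\mathbb Q(\zeta_p)$. In both cases $L(C,s)=L(\psi,s)$ for a character $\psi$ as in the introduction, by the theorems of Deuring and Weil, and $A$ is the Jacobian of $C_K$ up to isogeny. The case $d=1$ is classical [3], [5].

For $d\ge2$, pull the $\xi_j$ back to $C_K$ and take their traces to the ground field. The regulator of the trace of $\xi_j$ is $\sum_v\operatorname{reg}_v(\xi_j)\,a_v^-$, where $a_v^-$ is twice the part of $a_v$ which is anti-invariant under complex conjugation. The classes $2\pi i\,a_v^-$ form a $\bar{\mathbb Q}$-basis of Beilinson's rational structure on Deligne cohomology. Now apply (0.1). □

For example, the Jacobian of the Fermat quintic is isogenous over $\mathbb Q$ to the cube of the Jacobian of $y^2+y=x^5$. This curve has analytic rank zero [30]. So the formula holds for the Fermat quintic, with a regulator of size six.

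The classes $\xi$ satisfy Beilinson's integrality condition. Indeed, $A$ has potentially good reduction, and at a prime of good reduction the obstruction lies in $H^1_{\mathcal M}(\,\cdot\,,\mathbb Q(1))$ of the special fiber, which is zero.

The hypothesis $L(\psi,1)\ne0$ enters only through Lemma 2.3, and sections 3 to 5 do not use it. When the central value vanishes, the line $N_0$ does not exist, and the proof of (2.2) breaks down. We have no substitute for the cup product in that case.
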